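\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\qed{\quad \vrule height7.5pt width4.17pt depth0pt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\begin{document}

\begin{center}
\textbf{Dehn Filling and the Volumes of Einstein Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\medskip

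\begin{abstract}
We show that closing a hyperbolic cusp of an Einstein manifold strictly decreases its volume, in every dimension. This holds for every complete Einstein manifold sufficiently close to the cusped one, with no assumption on the curvature or topology of the filling, and with no nondegeneracy assumption. It follows that the volumes of Einstein Dehn fillings form a well-ordered set of type $\omega^\omega$ and that volume is finite-to-one on these fillings, which answers a question of Anderson. We also extend the Neumann--Zagier formula to all dimensions.
\end{abstract}

\section{Introduction}

This article is about what happens to the volume of an Einstein manifold when its cusps are closed up. We will show that it always goes down, and use this to extend the J\o rgensen--Thurston description of the volumes of hyperbolic 3-manifolds to Einstein Dehn fillings of any dimension. We first give some background and state the results, and then outline the argument.

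Throughout, manifolds are connected and of dimension $n\geq 3$, and \emph{Einstein} means $\Ric=-(n-1)g$.

\begin{definition}
An end of a Riemannian manifold is a hyperbolic cusp if it is diffeomorphic to $F\times[0,\infty)$, where $(F,\gamma_0)$ is a closed flat manifold, in such a way that
\[
g-(dt^2+e^{-2t}\gamma_0)
\]
and all of its covariant derivatives tend to zero as $t\to\infty$. An Einstein manifold with $q$ hyperbolic cusps is a complete Einstein manifold which is the union of a compact set and $q\geq0$ such ends.
\end{definition}

For $n=3$ these are the hyperbolic manifolds of finite volume. J\o rgensen and Thurston \cite{Th} proved that their volumes form a closed, well-ordered subset of $\R$ of order type $\omega^\omega$, and that each volume occurs finitely often. The central fact is that Dehn filling strictly decreases volume. Neumann and Zagier \cite{NZ} computed the amount lost, to leading order.

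Anderson \cite{A1} and Bamler \cite{Ba} extended Dehn filling to higher dimensions. Let $N$ be a hyperbolic manifold of finite volume whose cusps have toric cross-sections $T_1,\dots,T_q$, with $q\geq1$. Choose a simple closed geodesic $\sigma_i\subset T_i$ for each $i$, and replace the $i$th cusp by a solid torus $D^2\times T^{n-2}$ with meridian $\sigma_i$. If all the lengths $\ell(\sigma_i)$ are large, the resulting manifold $M_\sigma$ carries an Einstein metric. Taking limits, one obtains Einstein metrics on partial fillings, where some cusps are left open; for these we write $\sigma_i=\infty$. Let $\cE$ be the class of all these Einstein manifolds in a given dimension. (A precise definition is in section 5.) There are versions of the construction in infinite volume, due to Craig \cite{Cr} and Li and Liu \cite{LL}.

In \cite[\S1]{A1}, Anderson raised the question of whether the set of volumes of $\cE$ is well-ordered, and whether volume is finite-to-one. For $n=4$ he observed that the Chern--Gauss--Bonnet formula gives $\vol(M_\sigma)<\vol(N)$. That argument is special to dimension 4. Moreover, it only compares a filling with a hyperbolic manifold, whereas the question requires us to compare it with the partial fillings, which are not hyperbolic. Our main result makes this comparison in general.

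\begin{theorem}\label{main}
Let $(N,g)$ be an Einstein $n$-manifold with $q$ hyperbolic cusps. Let $(M_j,g_j)$ be any sequence of complete Einstein $n$-manifolds which converges to $(N,g)$ in the pointed Gromov--Hausdorff topology. Then $\vol(M_j)\to\vol(N)$, and for all large $j$, $M_j$ is an Einstein manifold with $q_j\leq q$ hyperbolic cusps. If $q_j<q$, then
\[
\vol(M_j)<\vol(N).
\]
If $q_j=q$, then $M_j$ is diffeomorphic to $N$ and has the same volume.
\end{theorem}

Note that the $M_j$ are not assumed to be Dehn fillings, to have bounded curvature, or even to have finite volume. The limit $N$ may be unstable and may have infinitesimal Einstein deformations. The answer to Anderson's question follows.

\begin{theorem}\label{order}
For each $n\geq4$, the volumes of the members of $\cE$ form a closed, well-ordered subset of $\R$ of order type $\omega^\omega$. Each volume is attained by only finitely many pairs $(N,\sigma)$.
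\end{theorem}

The proof of Theorem \ref{main} also identifies the loss of volume.

\begin{theorem}\label{NZ}
Let $N$ be a hyperbolic $n$-manifold of finite volume with toric cusps, $n\geq4$. As $\min_i\ell(\sigma_i)\to\infty$, the closed Einstein fillings satisfy
\[
\vol(N)-\vol(M_\sigma)=\frac{1+o(1)}{2(n-1)}\left(\frac{4\pi}{n-1}\right)^{n-1}\sum_{i=1}^q\frac{\area(T_i)}{\ell(\sigma_i)^{n-1}}.
\]
\end{theorem}

Setting $n=3$ gives the constant $\pi^2$ of Neumann and Zagier.

Volume is locally constant on the moduli space of Einstein metrics on a closed manifold \cite[Ch.~12]{Be}, so Theorem \ref{main} has one more immediate consequence.

\begin{corollary}\label{comp}
No sequence in a single connected component of the moduli space of Einstein metrics on a closed manifold can converge to an Einstein manifold with $q\geq1$ hyperbolic cusps.
\end{corollary}

To prove Theorem \ref{main} we run the gluing construction backwards. Instead of closing the cusps of $N$ to get an approximate solution on $M_j$, we reopen the cusps of $M_j$ to get an approximate solution on $N$.

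First we follow each cusp of $N$ into $M_j$, by a foliation with leaves of constant mean curvature, until it stops looking like a cusp. Say that this first happens at depth $R$. The absence of a curvature bound is the main difficulty here, and we deal with it using results of Colding--Naber \cite{CN} and Naber--Zhang \cite{NaZ}. Whatever lies beyond the last leaf, the Heintze--Karcher inequality \cite{HK} shows that it has less volume than a cusp would, by an amount comparable to $e^{-(n-1)R}$.

The rest of the manifold also changes, and could in principle make up for this loss. To see that it does not, we cut $M_j$ at a depth much smaller than $R$ and attach exact cusps. The result is very nearly a critical point of the Einstein--Hilbert functional on $N$. A \L ojasiewicz inequality then shows that the value of the functional differs from its value at $g$ by $o(e^{-(n-1)R})$.

We will write $m=n-1$ and $E(g)=\Ric_g+mg$. The curvature tensor is $\Rm$, and $\area$ denotes the volume of a hypersurface. Constants $C$ may change from line to line, but never depend on $j$. We suppress the index of the cusp when this causes no confusion.

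In section 2 we construct the foliations and the approximate solutions. Section 3 sets up the function spaces and operators on $N$, and section 4 contains the estimate on the Einstein--Hilbert functional. The three theorems are proved in section 5.

\section{Construction of Approximate Solutions}

In this section $M$ is a complete Einstein manifold, and $(F,\gamma_0)$ is one of the finitely many cusp cross-sections of $N$. Constants may depend on these cross-sections but not on $M$.

We will use three known results.

\begin{itemize}
\item[(R1)] (\cite{A2}, \cite{Co}) Suppose balls in complete $n$-manifolds of constant, uniformly bounded Ricci curvature converge in the Gromov--Hausdorff sense to a ball in a smooth $n$-manifold. Then the convergence is smooth on compact subsets of the interior.
\item[(R2)] (\cite[Theorem 1.1]{CN}) There are $\alpha,C>0$, depending only on $n$, such that if $c:[-1,1]\to M$ is a minimizing unit speed geodesic, then
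\[
d_{GH}\big(B(c(s),r),B(c(0),r)\big)\leq Cr|s|^\alpha\qquad\mbox{for } |s|,\,r\leq C^{-1}.
\]
\item[(R3)] (\cite{NaZ}) There are $\epsilon,C>0$, depending only on $n$, with the following property. Suppose that $r\leq1$, that $B(x,2r)\subset M$ is within Gromov--Hausdorff distance $\epsilon r$ of the interval $(-2r,2r)$, and that the image of $\pi_1(B(x,\epsilon r))$ in $\pi_1(B(x,2r))$ contains $\Z^{n-1}$. Then $|\Rm|\leq Cr^{-2}$ on $B(x,r)$.
\end{itemize}

Together, they show that a long geodesic through a thin cylinder forces a curvature bound on a region of definite size.

\begin{lemma}\label{ahead}
There are $\Lambda,\epsilon_0,r_0,K>0$ with the following property. Let $c:[-1,1]\to M$ be a minimizing unit speed geodesic and let $\epsilon<\epsilon_0$. Suppose that $B(c(0),\Lambda\epsilon)$, with distances divided by $\epsilon$, is within Gromov--Hausdorff distance $\epsilon_0$ of a ball of radius $\Lambda$ in $\R\times(F,\gamma)$, where $\gamma$ is flat and $\frac13\gamma_0\leq\gamma\leq3\gamma_0$. Then $|\Rm|\leq K$ on $B(c(0),4r_0)$.
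\end{lemma}
\textbf{Proof:} Let $\Lambda=1000\operatorname{diam}(F,\gamma_0)$. Given $\epsilon_1>0$, (R2) provides $s_1>0$ such that, if $\epsilon_0$ is small, all the rescaled balls $B(c(s),\Lambda\epsilon)$ with $|s|\leq s_1$ are $\epsilon_1$-close to the model ball. The center necessarily corresponds to a point near the middle cross-section. The model cylinders form a compact family up to isometry. So by (R1) we can fix $\epsilon_1$, and hence $s_1$, so that each $B(c(s),\Lambda\epsilon/2)$ lies in a cylindrical chart in which the rescaled metric is $C^2$-close to the product.

Take points along $c|_{[-s_1,s_1]}$ at spacing $\Lambda\epsilon/10$, and let $F_i$ be the cross-section through the $i$th point in its own chart. In that chart, $F_{i-1}$ and $F_{i+1}$ are closed, embedded, almost totally geodesic hypersurfaces of bounded diameter, so they are graphs over $F_i$. Since $c$ is minimizing, they lie on opposite sides of $F_i$, and the product regions between consecutive cross-sections do not overlap.

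The union of these regions is diffeomorphic to $F\times[0,1]$ and lies within distance $C\epsilon$ of $c$. Its boundary is at distance at least $s_1-C\epsilon$ from $c(0)$, so it contains $B(c(0),s_1/2)$. This ball is therefore $C\epsilon$-close to an interval, and the fundamental group of the cross-section through $c(0)$ injects into its fundamental group. That group contains $\Z^{n-1}$ by Bieberbach's theorem. Now apply (R3) with $r=4r_0=s_1/4$. \qed

\medskip

We enlarge $K$, if necessary, so that it is at least twice the value of $|\Rm|$ on hyperbolic space.

We will describe the thin parts of $M$ by foliations of constant mean curvature, in the spirit of Hamilton's treatment of cusps \cite{Ha}. Consider a metric
\begin{equation}\label{form}
u^2dt^2+e^{-2t}\gamma_t
\end{equation}
on $F\times[a,b]$, where $u>0$ is a function and the $\gamma_t$ are metrics on $F$. We allow $b=\infty$, in which case the interval is $[a,\infty)$. Let $\Sigma_t=F\times\{t\}$ and $\nu=u^{-1}\partial_t$. Let $S=-\nabla\nu$ be the shape operator, $H=\tr S$, and $B=S-\frac HmI$. In an exact cusp, $u=1$ and $S=I$.

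\begin{definition}
A neck over $[a,b]$ is an embedding of $F\times[a,b]$ in $M$ for which the metric has the form (\ref{form}), each leaf $\Sigma_t$ has constant mean curvature and area $e^{-mt}\vol(F,\gamma_0)$, and
\begin{itemize}
\item[(N1)] $\frac12\gamma_0\leq\gamma_t\leq2\gamma_0$,
\item[(N2)] $|S-I|\leq\delta$,
\item[(N3)] $|\Rm|\leq K$ within distance $r_0$ of each leaf.
\end{itemize}
\end{definition}

Here $\delta$ is a small constant depending only on $n$, and $a$ will always be large in terms of the constants chosen so far.

We write $\cO$ for a family of tensors on $F$ whose $k$th covariant derivative with respect to $\gamma_t$ is bounded by $C_{k,l}e^{-lt}$ for all $k,l\geq0$, with constants independent of the neck. Such terms are unaffected by multiplication by powers of $e^t$, so it does not matter whether we measure them in $\gamma_t$ or in $e^{-2t}\gamma_t$. Up to such terms, the Einstein equations on a neck are ODEs.

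\begin{lemma}\label{neck}
On any neck there are flat metrics $\bar\gamma_t$ with $\gamma_t-\bar\gamma_t=\cO$. Furthermore $\nabla S=\cO$, and
\begin{align}
H^2&=m^2+\tfrac m{m-1}|B|^2+\cO,& u&=\tfrac mH+\cO,\label{con}\\
\partial_tB&=mB+\cO,&\partial_t\gamma_t&=-2u\,\gamma_t(B\cdot,\cdot)+\cO.\label{evo}
\end{align}
If $b-a\geq1$, the $t$-derivatives of the error terms in (\ref{con}) and (\ref{evo}) are also $\cO$. Finally, $0.9\gamma_a\leq\gamma_t\leq1.1\gamma_a$, and for every $l$,
\begin{equation}\label{decay}
|B|\leq4\delta e^{m(t-b)}+C_le^{-lt}.
\end{equation}
\end{lemma}
\textbf{Proof:} Pull the metric back by the exponential map at a point of a leaf. By (N3) and the Einstein equation, we get bounds on all derivatives of the metric in harmonic coordinates on a ball of definite size. By (N2), the leaf is locally a graph of bounded $C^2$ norm. It has constant mean curvature, so the Schauder estimates bound all of its derivatives. In the rescaled metric $\gamma_t$, this says that
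\begin{equation}\label{scaled}
|\nabla^kS|\leq C_ke^{-kt},\qquad|\nabla^k\Rm_{\gamma_t}|\leq C_ke^{-(k+2)t}.
\end{equation}

By (N1) and Cheeger--Gromov compactness, $(F,\gamma_t)$ is smoothly close, up to diffeomorphism, to a member of a compact family of flat manifolds. Pass to a finite normal cover of $F$ which is a torus. For large $t$, its harmonic 1-forms are close to parallel, so its Albanese map is a diffeomorphism and gives periodic harmonic coordinates. Let $\bar\gamma_t$ be the average of $\gamma_t$ in these coordinates. It is invariant under the deck group, so it descends to $F$.

The tensor $v=\gamma_t-\bar\gamma_t$ has mean zero and tends to zero in every $C^k$ as $t\to\infty$, uniformly over all necks. In harmonic coordinates,
\[
-2\Ric_{\gamma_t}=\Delta_{\bar\gamma_t}v+v*\partial^2v+\partial v*\partial v.
\]
So for $k>m$, using Fourier series,
\[
\|v\|_{H^{k+2}}\leq C\|\partial^k\Delta_{\bar\gamma_t}v\|_{L^2}\leq C\|\nabla^k\Ric_{\gamma_t}\|_{L^2}+C\|v\|_{H^{k+2}}^2.
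\]
The last term can be absorbed for large $t$. Since $k$ is arbitrary, (\ref{scaled}) gives $v=\cO$. The coordinate derivatives $\partial^kS$ are then $O(e^{-kt})$, and the Poincar\'e inequality gives $\nabla S=\cO$.

Let $\Ric_\Sigma$ be the Ricci endomorphism of a leaf. The Gauss equation and the variation formula for the shape operator, combined with $E=0$, are
\begin{align}
H^2-|S|^2&=m(m-1)+\tr\Ric_\Sigma,\label{gauss}\\
\partial_tS&=\nabla^2_\Sigma u+u(HS-mI-\Ric_\Sigma),\label{ric}\\
\partial_tH&=\Delta_\Sigma u+(|S|^2-m)u,\label{jac}
\end{align}
where $\Delta_\Sigma=\tr\nabla_\Sigma^2$. The first gives the formula for $H^2$. Since $\frac d{dt}\area(\Sigma_t)=-\int uH$, the mean value of $u$ on the leaf is exactly $m/H$. In (\ref{jac}), the left side is constant on the leaf, $|S|^2$ is bounded and is constant up to $\cO$, and the first nonzero eigenvalue of $-\Delta_\Sigma$ is at least $C^{-1}e^{2t}$. Hence $u-m/H=\cO$. Now (\ref{evo}) follows from (\ref{ric}) and the identity $\partial_t\gamma_t=2\gamma_t((I-uS)\cdot,\cdot)$.

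Differentiating these equations repeatedly shows that each derivative of $u$, $S$ and $\gamma_t$, in $t$ and along $F$, is bounded by some power of $e^t$. The claim about $t$-derivatives follows by interpolation.

To get (\ref{decay}), integrate the equation for $B$ backwards from $b$, using (N1) to compare norms. (If $b=\infty$, take a limit.) Thus $\int|\partial_t\gamma_t|\,dt\leq C(n)\delta+Ce^{-a}$, which gives the bound on $\gamma_t$. \qed

\medskip

In particular $u$ is close to 1. Also, the covariant derivative of $\partial_t\gamma_t$ is $\cO$. Integrating in $t$, we see that
\begin{equation}\label{conn}
\mbox{the connections of $\gamma_t$ and $\gamma_s$ differ by $\cO$, uniformly in $s\geq t$.}
\end{equation}

We now show that a neck can only end close to where the manifold itself closes up.

\begin{proposition}\label{prolong}
There are $D,c_0>0$ with the following property. Let $\Omega\subset M$ be a compact domain. Suppose that each component of $\partial\Omega$ is the first leaf of a neck over an interval $[a,b]$, with $b\geq a+10$ and $0.9\gamma_0\leq\gamma_a\leq1.1\gamma_0$, and that these necks are disjoint from each other and from the interior of $\Omega$. Then they extend to disjoint necks over intervals $[a,R_i]$, $R_i\leq\infty$, whose union $U$ with $\Omega$ is closed. Every point of $M\setminus U$ is within distance $D$ of a last leaf $\Sigma_{R_i}$, and
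\begin{equation}\label{cap}
\vol(M\setminus U)\leq\frac{1-c_0}m\sum_{R_i<\infty}\area(\Sigma_{R_i}).
\end{equation}
\end{proposition}
\textbf{Proof:} We extend the necks one at a time, and let $U$ denote the union at the current stage. Since $u\geq\frac12$, an infinite neck is properly embedded, so $U$ is always closed. Let $\Sigma_t$ be the last leaf of the neck being extended. We claim that the neck extends further unless one of the following holds:
\begin{itemize}
\item[(A)] $|S-I|=\delta$ somewhere on $\Sigma_t$;
\item[(B)] there is no point $y$ with $d(y,U)=d(y,\Sigma_t)=2$.
\end{itemize}

Suppose that neither holds. Join a point of $\Sigma_{t-2}$ to such a $y$ by a minimizing geodesic. Its length is less than 5, which is too short to traverse any other neck, so it leaves $U$ through $\Sigma_t$. Let $\epsilon=e^{-t}$. The geodesic crosses $\Sigma_{t-4\Lambda\epsilon}$ at distance more than 1 from its endpoints. The ball of radius $2\Lambda\epsilon$ about the crossing point lies in the neck, so Lemma \ref{neck} shows that the hypothesis of Lemma \ref{ahead} holds there. Hence $|\Rm|\leq K$ within distance $2r_0$ of $\Sigma_t$.

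Consider the map which sends a normal graph over $\Sigma_t$ to its area and its mean curvature modulo constants. Its linearization is invertible, by the eigenvalue bound used for (\ref{jac}). So the family of leaves extends uniquely a little past $t$. Its normal speed solves (\ref{jac}) and is therefore positive, and following the normal trajectories puts the metric in the form (\ref{form}). Conditions (N1)--(N3) all hold with room to spare, so the claim follows.

Next, suppose that we have a neck over every $[a,t']$ with $t'<t<\infty$. By Lemma \ref{neck}, the leaves converge smoothly to an immersed leaf $\Sigma_t$ satisfying (N1)--(N3). We must check that $U$ stays embedded when this leaf is added. If a point of $\Sigma_t$ had the same image as another point, then the images of their neighborhoods would overlap in an open set, except possibly when both are boundary points with opposite outward normals. In that case we use $S>0$. In normal coordinates $(\xi,z)\in\R^m\times\R$, the two images locally contain $\{z<c|\xi|^2\}$ and $\{z>-c|\xi|^2\}$ for some $c>0$, so they overlap again. An open overlap contradicts embeddedness before time $t$.

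Thus each neck extends either forever, or to a last leaf satisfying (A) or (B). Condition (B) persists when other necks are later added to $U$.

Any point of $M\setminus U$ is joined to $U$ by a shortest geodesic. This leaves some last leaf in the direction $\nu$, and has no focal point in its interior. By the Heintze--Karcher inequality \cite{HK}, the Jacobian of the normal exponential map at distance $s$ along it is at most
\[
\Big(\cosh s-\frac Hm\sinh s\Big)^m,
\]
and the expression in parentheses stays nonnegative. In case (B) the geodesic has length less than 2. In case (A), (\ref{con}) gives $H\geq m+c(n)\delta^2$, so the length is again bounded, by some $D=D(n)\geq2$. In both cases $H\geq m-Ce^{-a}$. The volume reached from this leaf is therefore at most
\[
\area(\Sigma_{R_i})\Big(\int_0^De^{-ms}ds+Ce^{-a}\Big).
\]
For large $a$, this gives (\ref{cap}) with $c_0=\frac12e^{-mD}$. \qed

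\medskip

Let us apply this first to $N$. The slices $\{t=\mbox{const}\}$ of a hyperbolic cusp have $S\to I$ and $\nabla S\to0$. After multiplying lengths by $e^t$, a neighborhood of a slice is close to a flat cylinder, and the mean curvature of the slice is within $o(e^{-2t})$ of a constant in $C^1$. The implicit function theorem gives a graph of constant mean curvature over the slice, of rescaled $C^{2,\alpha}$ size $o(e^{-2t})$. These graphs still have $S\to I$, and by (\ref{jac}) they foliate. Labelling them by area, we get a neck over $[a,a+10]$ in each cusp, with $\gamma_a$ close to $\gamma_0$.

These necks must extend forever, since otherwise Proposition \ref{prolong} would make the corresponding end bounded. From now on we use them as our coordinates on the cusps. By Lemma \ref{neck} with $b=\infty$, there is a flat metric $\gamma_\infty$ on each cross-section such that
\begin{equation}\label{asym}
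g-g_c=O(e^{-lt})\quad\mbox{for all $l$},\qquad\mbox{where }g_c=dt^2+e^{-2t}\gamma_\infty,
\end{equation}
and likewise for all derivatives. The same reasoning shows that any infinite neck is a hyperbolic cusp.

Now let $M_j\to N$ be as in Theorem \ref{main}. By (R1), the convergence is smooth on compact sets. Conditions (N1)--(N3) hold on $N$ with room to spare. So the implicit function theorem, applied to each leaf, gives necks in $M_j$ over intervals $[a,b_j]$ with $b_j\to\infty$. They converge to the necks of $N$, and their first leaves bound a compact domain $\Omega_j$. Extend them by Proposition \ref{prolong} to necks over $[a,R_i]$. For a constant $\kappa\in(0,\frac12)$, to be chosen in section 4, set
\[
R=\min_iR_i,\qquad T=\kappa R,\qquad\eta=e^{m(T-R)}.
\]
These depend on $j$, and $R\to\infty$. If $R=\infty$, we take $T=\infty$ and $\eta=0$. Let $U_T\subset M_j$ be the union of $\Omega_j$ and the parts $\{t\leq T\}$ of the necks. Our approximate solutions are obtained by attaching exact cusps to $U_T$.

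\begin{proposition}\label{approx}
For large $j$ there are metrics $\tilde g_j$ on $N$, and $\gamma_\infty$-parallel metrics $\gamma^j\to\gamma_\infty$ on each cross-section, with the following properties.
\begin{itemize}
\item[(a)] $\tilde g_j\to g$ smoothly on compact sets, and on the cusps $|\nabla^k(\tilde g_j-dt^2-e^{-2t}\gamma^j)|\leq C_ke^{-t}$ for all $k$.
\item[(b)] The complement of $\{t>T\}$ in $(N,\tilde g_j)$ is isometric to $U_T$. The tensor $E(\tilde g_j)$ is supported in $\{T\leq t\leq T+1\}$, and $|\nabla^kE(\tilde g_j)|\leq C_k\eta$.
\item[(c)] If $R<\infty$, then
\[
\int_{\{t\geq T\}}\Big(1-\frac{\tr E(\tilde g_j)}{2m}\Big)dV_{\tilde g_j}=\frac1m\area(\partial U_T)+O(\eta^2e^{-mT}).
\]
\end{itemize}
\end{proposition}
\textbf{Proof:} On each neck of $M_j$, let $\hat g=dt^2+e^{-2t}\bar\gamma_T$. (If $T=\infty$, use the limit of the $\gamma_t$.) By Lemma \ref{neck} and (\ref{conn}), for $t\leq T+1$ we have
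\begin{equation}\label{close}
|\nabla^k(g_j-\hat g)|\leq C_{k,l}(\eta+e^{-lt}),
\end{equation}
with derivatives taken in $\hat g$. Let $\chi$ be a cutoff function equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Replace the neck by $F\times[a,\infty)$ with the metric
\[
\tilde g_j=\hat g+\chi(t-T)(g_j-\hat g).
\]
Choosing $l\geq2m/\kappa$, we have $e^{-lT}\leq\eta^2$. Since $\hat g$ is hyperbolic, the estimate in (b) follows.

On $\{T\leq t\leq T+1\}$, equations (\ref{con})--(\ref{decay}) give $u=1+O(\eta^2)$. They also show that, up to $O(\eta^2)$, the tensor $\gamma_t-\bar\gamma_T$ is parallel and trace-free for $\bar\gamma_T$. So there
\[
\tilde g_j=\hat g+e^{-2t}p(t)+O(\eta^2)\quad\mbox{in }C^2,
\]
where $p(t)=O(\eta)$ is parallel and trace-free on $F$. The tensor $e^{-2t}p(t)$ has zero trace and zero divergence in $\hat g$. It therefore changes neither the volume form nor the scalar curvature to first order, and (c) follows.

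It remains to identify the new manifold with $N$. For fixed $t$, the metrics $\gamma_t$ of $M_j$ converge to those of $N$, so (\ref{close}) shows that $\bar\gamma_T\to\gamma_\infty$ smoothly. By the local form of Bieberbach's theorem, there are diffeomorphisms $\psi_j\to\mathrm{id}$ of $F$ such that $\gamma^j=\psi_j^*\bar\gamma_T$ is $\gamma_\infty$-parallel. Use the neck coordinates composed with $\psi_j$ for $t\geq a+1$, use the maps given by the smooth convergence on the compact part, and interpolate on $\{a\leq t\leq a+1\}$. Then (a) follows from (\ref{close}), because $\eta\leq e^{-T}$. \qed

\section{Analytic Preliminaries}

From here until section 5 we work on the fixed manifold $(N,g)$. Extend $t$ to a smooth function on all of $N$.

\begin{definition}
Let $\cH^k$ be the Hilbert space of tensors of a given type with norm
\[
\|h\|_k^2=\sum_{p\leq k}\int_N|\nabla^ph|^2e^{nt}\,dV.
\]
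\end{definition}

Each slab $\{p\leq t\leq p+1\}$ has a cover of degree comparable to $e^{mp}$ with uniformly bounded geometry. On the cusps, $\|h\|_k^2$ is comparable to the sum over $p$ of $e^p$ times the squared $H^k$ norm of $h$ on this cover. So the collapse does not affect the interior elliptic estimates or the Sobolev embedding and multiplication theorems. We fix $k>n$. Note that a tensor which is $O(e^{-t})$ with all of its derivatives lies in $\cH^k$.

The tensors $\tilde g_j-g$ need not decay, because the flat cross-sections move. As in \cite{Ba}, we treat these variations separately. Let $\cT$ be the finite-dimensional space spanned by the tensors $(1-\chi(t-a))e^{-2t}p$, where $p$ is a parallel symmetric form on one of the $(F,\gamma_\infty)$. By Proposition \ref{approx}(a), (\ref{asym}) and dominated convergence,
\begin{equation}\label{conv}
\tilde g_j-g\longrightarrow0\quad\mbox{in }\cT\oplus\cH^{k+4}.
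\end{equation}

Let $\beta=\delta_g+\frac12d\tr_g$ be the Bianchi operator of $g$. We will need the operators
\[
Lh=2\big(DE_g(h)+\delta_g^*\beta h\big)=\nabla^*\nabla h-2\mathring Rh,\qquad PX=\beta(\mathcal L_Xg)=\nabla^*\nabla X+mX,
\]
acting on symmetric forms and on vector fields (identified with 1-forms) respectively. Here $\mathring R$ is the usual action of the curvature on symmetric forms.

\begin{lemma}\label{fred}
The operator $L:\cH^{k+2}\to\cH^k$ has finite-dimensional kernel and closed range. The operator $P:\cH^{k+3}\to\cH^{k+1}$ is an isomorphism.
\end{lemma}
\textbf{Proof:} Let $L_c$ be the corresponding operator for $g_c$. Suppose first that $h$ is supported in $\{t\geq t_0\}$. Write $h=\bar h+h'$, where $\bar h$ is the average of $h$ over the translations of the torus covering $F$. Averaging commutes with $L_c$. The Poincar\'e inequality on the cross-sections gives
\[
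\|h'\|_0\leq Ce^{-t_0}\|h\|_1.
\]

On invariant tensors, in an orthonormal frame, $L_c$ is a direct sum of the operators
\begin{equation}\label{ode}
-\partial_t^2+m\partial_t+c
\end{equation}
(see \cite[\S4]{Cr}). Here $c=0$ on the trace-free tangential part, $c=m+1$ on the mixed part, and $c=2m$ on the $dt^2$ component and on the tangential trace. The norm of an invariant component $f$ is comparable to $(\int f^2e^tdt)^{1/2}$. After conjugating by $e^{t/2}$, the symbol of (\ref{ode}) is
\[
\xi^2+i(m+1)\xi+c-\tfrac m2-\tfrac14,
\]
which has no real zero. By Plancherel's theorem, $\|\bar h\|_0\leq C\|L_ch\|_0$.

Combine these two bounds with the elliptic estimate $\|h\|_{k+2}\leq C(\|Lh\|_k+\|h\|_0)$ and with (\ref{asym}). For large $t_0$ we get $\|h\|_{k+2}\leq C\|Lh\|_k$. For general $h$, a cutoff now gives
\[
\|h\|_{k+2}\leq C\big(\|Lh\|_k+\|h\|_{H^{k+1}(N_0)}\big)
\]
for a compact set $N_0$. The first statement follows from Rellich's theorem.

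The same proof applies to $P+\lambda$ for every $\lambda\geq0$, with $c=m+1+\lambda$ or $c=2m+\lambda$. So these operators all have the same index. For large $\lambda$ they are invertible by the Lax--Milgram theorem, since $|dt|$ is bounded. Finally, $P$ is injective by integration by parts. \qed

\medskip

We can now put nearby metrics into Bianchi gauge. The gauge condition is imposed only on the decaying part.

\begin{lemma}\label{gauge}
If $\tau+h$ is small enough in $\cT\oplus\cH^{k+4}$, there is a diffeomorphism $\phi$ of $N$ such that $\phi^*(g+\tau+h)=g+\tau+h'$, where $\beta h'=0$ and $\|h'\|_{k+2}$ is as small as we please. Moreover
\[
\|E(g+\tau+h')\|_k\leq C\|E(g+\tau+h)\|_k.
\]
\end{lemma}
\textbf{Proof:} This is the usual slice argument \cite{Eb}. For a small vector field $X\in\cH^{k+3}$, let $\phi_X(x)=\exp_x(X(x))$. This is a proper local diffeomorphism homotopic to the identity, hence a diffeomorphism. The local estimates for composition, applied on the covers of the slabs, show that $\phi_X^*$ is uniformly bounded on $\cH^k$, and that
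\[
(\tau,h,X)\longmapsto h'=\phi_X^*(g+\tau+h)-g-\tau
\]
is a $C^1$ map into $\cH^{k+2}$. At the origin, the derivative of $\beta h'$ with respect to $X$ is $P$. Now apply Lemma \ref{fred} and the implicit function theorem. \qed

\section{Control of the Volume}

We normalize the Einstein--Hilbert functional so that it equals the volume on Einstein metrics:
\[
\cV(g')=\int_N\Big(1-\frac{\tr E(g')}{2m}\Big)dV_{g'}.
\]
Since $N$ has finite volume, $\cV$ is well-defined and real-analytic on the metrics which are uniformly $C^2$-close to $g$. Its first variation is
\begin{equation}\label{first}
D\cV_{g'}(h)=\frac1{2m}\int_N\Big\langle E(g')-\frac12(\tr E(g'))g',\,h\Big\rangle dV_{g'}.
\end{equation}
There is no boundary term, because $h$ and $\nabla h$ are bounded and the areas of the cross-sections tend to zero.

The following estimate takes the place of a nondegeneracy hypothesis. We prove it by Simon's reduction to finite dimensions \cite{Si}. Related inequalities are known for closed, ALE and conformally compact Einstein manifolds (\cite{Kr}, \cite{DO}, \cite{KY}).

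\begin{proposition}\label{loj}
There are $\theta\in(0,1]$ and $C$ such that, for all small $x\in\cT\oplus\cH^{k+4}$,
\[
|\cV(g+x)-\vol(N,g)|\leq C\|E(g+x)\|_k^{1+\theta}.
\]
\end{proposition}
\textbf{Proof:} Let $\mathcal X=\cT\oplus\cH^{k+2}$. Since $\cV$ is invariant under diffeomorphisms, Lemma \ref{gauge} reduces us to the case where $x=\tau+h$ is small in $\mathcal X$ and $\beta h=0$. Define
\[
\Phi(\tau+h)=E(g+\tau+h)+\delta_g^*\beta h.
\]
Far out in the cusps, $g_c+\tau$ is exactly hyperbolic, and $g-g_c$ lies in $\cH^{k+2}$. By the multiplication theorem, $\Phi$ is therefore a real-analytic map from a neighborhood of $0\in\mathcal X$ to $\cH^k$.

The derivative of $\Phi$ at 0 agrees with $\frac12L$ on a subspace of finite codimension. By Lemma \ref{fred}, it has a finite-dimensional kernel $\mathcal K$ and a closed range $\mathcal R$. Let $\pi_{\mathcal K}$ and $\pi_{\mathcal R}$ be the orthogonal projections onto these. By the inverse function theorem,
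\[
\Psi=(\pi_{\mathcal K},\pi_{\mathcal R}\Phi):\mathcal X\longrightarrow\mathcal K\oplus\mathcal R
\]
has an analytic inverse near 0. Put $x_\xi=\Psi^{-1}(\xi,0)$ and $f(\xi)=\cV(g+x_\xi)$. Then $f$ is an analytic function on a finite-dimensional space, with a critical point at 0. The gradient inequality of \L ojasiewicz \cite{Lo} gives $\theta\in(0,1]$ such that, near 0,
\begin{equation}\label{fin}
|f(\xi)-f(0)|\leq C|\nabla f(\xi)|^{1+\theta}.
\end{equation}

For our given $x$, let $\xi=\pi_{\mathcal K}x$ and $e=\|E(g+x)\|_k=\|\Phi(x)\|_k$. Since $\Psi^{-1}$ is Lipschitz, $\|x-x_\xi\|_{\mathcal X}\leq Ce$. It follows that $\sup|E|\leq Ce$ for every metric on the segment from $g+x$ to $g+x_\xi$. By (\ref{first}),
\[
|\cV(g+x)-f(\xi)|\leq Ce^2\qquad\mbox{and}\qquad|\nabla f(\xi)|\leq Ce.
\]
Together with (\ref{fin}), this is the desired estimate. \qed

\medskip

We now fix $\kappa\in(0,\frac12)$ so small that
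\begin{equation}\label{kappa}
(1+\theta)\big(m-(m+\tfrac12)\kappa\big)>m.
\end{equation}

\begin{proposition}\label{thick}
As $j\to\infty$ through indices with $R<\infty$,
\begin{equation}\label{key}
\vol(N)=\vol(U_T)+\frac1m\area(\partial U_T)+o(e^{-mR}).
\end{equation}
For large $j$ with $R=\infty$, $M_j$ is diffeomorphic to $N$ and $\vol(M_j)=\vol(N)$.
\end{proposition}
\textbf{Proof:} By (\ref{conv}), Proposition \ref{loj} applies to $\tilde g_j$ for large $j$. If $R=\infty$, then $U_T=M_j$, so $(N,\tilde g_j)$ is isometric to $M_j$ and $E(\tilde g_j)=0$. This gives the second statement.

If $R<\infty$, Proposition \ref{approx}(b) gives
\[
\|E(\tilde g_j)\|_k\leq Ce^{T/2}\eta=Ce^{-(m-(m+1/2)\kappa)R}.
\]
By (\ref{kappa}), $\cV(\tilde g_j)=\vol(N)+o(e^{-mR})$. On the other hand, parts (b) and (c) of Proposition \ref{approx} give
\[
\cV(\tilde g_j)=\vol(U_T)+\frac1m\area(\partial U_T)+O(e^{-m(2-\kappa)R}).\qed
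\]

\section{Conclusions}

We can now put the two parts of $M_j$ back together.

\medskip

\noindent\textbf{Proof of Theorem \ref{main}:} By Proposition \ref{prolong}, $M_j$ is the union of a compact set and its infinite necks, and these are hyperbolic cusps. Thus $q_j\leq q$, with equality exactly when $R=\infty$. That case, which includes $q=0$, is covered by Proposition \ref{thick}.

Suppose that $R<\infty$. The mean of $u$ on a leaf is $m/H$, which is at most $1+C_le^{-lt}$ by (\ref{con}). So the part of the $i$th neck beyond $\Sigma_T$ has volume
\[
\int_T^{R_i}\frac mH\area(\Sigma_t)\,dt\leq\frac1m\big(\area(\Sigma_T)-\area(\Sigma_{R_i})\big)+o(e^{-mR}),
\]
where $\area(\Sigma_\infty)=0$ and we have taken $l>m/\kappa$. Adding (\ref{cap}) and using (\ref{key}), we obtain
\[
\vol(M_j)\leq\vol(N)-\frac{c_0}m\sum_i\area(\Sigma_{R_i})+o(e^{-mR}).
\]
The sum is at least $C^{-1}e^{-mR}$, so $\vol(M_j)<\vol(N)$ for large $j$. Finally, smooth convergence on compact sets gives $\liminf\vol(M_j)\geq\vol(N)$. \qed

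\begin{corollary}\label{compact}
Let $\mathcal F$ be a family of pointed Einstein $n$-manifolds with hyperbolic cusps which is compact in the pointed Gromov--Hausdorff topology. Then its set of volumes is compact and well-ordered.
\end{corollary}
\textbf{Proof:} Volume is continuous on $\mathcal F$ by Theorem \ref{main}. A sequence with strictly decreasing volumes would have a subsequence converging to a manifold of smaller volume, which the theorem forbids. \qed

\medskip

To apply this to Dehn fillings, we recall how their metrics are constructed. Let $N$ be hyperbolic with toric cusps. On the $i$th solid torus one puts a quotient of the black hole metric
\begin{equation}\label{bh}
V^{-1}dr^2+Vd\vartheta^2+r^2g_{\R^{n-2}},\qquad V=r^2-r^{2-m},\quad r\geq1,
\end{equation}
where $\vartheta$ has period $4\pi/m$. It is cut off at the radius $r_i$ where $\frac{4\pi}m\sqrt{V(r_i)}=\ell(\sigma_i)$, and the quotient is chosen so that the boundary is isometric to $T_i$. Interpolating with the hyperbolic metric in a unit collar gives an approximate solution $g_\sigma^0$ on $M_\sigma$.

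\begin{theorem}\label{bamler} (\cite[Theorem 1.1 and its proof in \S5]{Ba}; see also \cite{A1}.)
If $\ell=\min_i\ell(\sigma_i)$ exceeds a constant $\ell_0(N)$, there is an Einstein metric $g_\sigma=g_\sigma^0+h$ on $M_\sigma$ with $\|h\|_{C^{2,\alpha}}\leq C\ell^{-m}$, the norm being taken in local covers. On each solid torus, $h$ differs from a constant change of the flat cross-section by at most $C(e^{-d_0/10}+e^{-d_1/10})$, where $d_0,d_1\geq2$ are the distances to the boundary and to the core.
\end{theorem}

The tensor $h$ solves an elliptic equation, so its higher derivatives are uniformly bounded. We take $\ell_0(N)$ large enough that $\vol(M_\sigma)\geq\frac12\vol(N)$.

Fix a basepoint in the thick part of $N$, and compactify the set of slopes of each cusp by one point $\infty$. Let $\cE(N)$ be the closure of the set of pairs consisting of $\sigma$ and the pointed manifold $(M_\sigma,g_\sigma)$. By Theorem \ref{bamler}, $\cE(N)$ is compact. Each member is an Einstein manifold with one hyperbolic cusp for each $\sigma_i=\infty$, since on such an end the term $e^{-d_1/10}$ disappears in the limit. The class $\cE$ is the union of the $\cE(N)$ over all $N$ of dimension $n$.

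\medskip

\noindent\textbf{Proof of Theorem \ref{order}:} By Wang's theorem \cite{Wa}, for $n\geq4$ there are only finitely many $N$ below any given volume. So only finitely many of the $\cE(N)$ contribute to any bounded interval. By Corollary \ref{compact}, the set of volumes is closed and well-ordered.

Suppose that infinitely many distinct $\sigma$ gave the same volume in some $\cE(N)$. A subsequence would converge to a member with more cusps. By Theorem \ref{main}, the volumes would converge to the volume of the limit while being strictly smaller, which is impossible for a constant sequence.

It remains to find the order type. By Theorem \ref{main}, an accumulation point of the volumes of members with at least $p$ cusps is the volume of a member with at least $p+1$ cusps. So on each bounded interval, some finite derived set of the set of volumes is empty. The order type is therefore at most $\omega^\omega$.

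Conversely, let $N$ have $q$ cusps. We claim that for any long slopes $\sigma_{p+1},\dots,\sigma_q$, there is a member with data $(\infty,\dots,\infty,\sigma_{p+1},\dots,\sigma_q)$ whose volume lies in the $p$th derived set. For $p=0$ there is nothing to prove. For the inductive step, let $\sigma_{p+1}\to\infty$, take a convergent subsequence, and apply Theorem \ref{main}. Thus the order type is at least $\omega^q$.

Finally, $q$ is unbounded among the finite covers of any one $N$. Otherwise every finite quotient of $\pi_1(N)$ would have an abelian subgroup of bounded index, namely the image of a cusp group. By residual finiteness, $\pi_1(N)$ would then satisfy a law $[x^d,y^d]=1$, although it contains a nonabelian free group. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{NZ}:} Take any sequence of closed fillings $M_j$ with $\ell\to\infty$. Then $M_j\to N$, and we use the notation of section 2. Each leaf $\Sigma_t$ of the $i$th neck cuts off a compact region $W_t$, on the side away from $\Omega_j$. Let
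\[
J_i(t)=\frac1m\area(\Sigma_t)-\vol(W_t).
\]
By (\ref{key}), $\vol(N)-\vol(M_j)=\sum_iJ_i(T)+o(e^{-mR})$. By (\ref{con}) and (\ref{decay}),
\[
J_i'(t)=\Big(\frac mH-1\Big)\area(\Sigma_t)=O\big(e^{m(t-2R_i)}+e^{-lt}\big).
\]
So for any fixed large $A$,
\begin{equation}\label{loss}
\vol(N)-\vol(M_j)=\sum_i\Big(J_i(R_i-A)+O(e^{-mA}e^{-mR_i})\Big)+o(e^{-mR}),
\end{equation}
where the constant in $O(\cdot)$ does not depend on $A$.

Next we locate the leaf $\Sigma=\Sigma_{R_i-A}$. By the Gauss, Codazzi and Einstein equations, the Weyl tensor on a neck is $O(|B|)+\cO$. The Weyl tensor of (\ref{bh}) has norm $c_nr^{-m}$, with $c_n>0$. Hence the core torus lies beyond $\Sigma$, and $r\geq C^{-1}e^A$ on $\Sigma$ for large $j$. By Proposition \ref{prolong}, the core is within distance $A+C$ of $\Sigma$, so also $r\leq Ce^A$ on $\Sigma$.

The leaf $\Sigma$ is embedded, has bounded second fundamental form, and has diameter tending to zero. It is therefore a graph over a torus $\{r=\rho\}$, with $C^1$ norm tending to zero, where $\rho$ is comparable to $e^A$. In the black hole metric, this torus has area $w_i\rho^m\sqrt{1-\rho^{-m}}$ and encloses volume $w_i(\rho^m-1)/m$, for a constant $w_i$. Evaluating the area at $r=r_i$ gives
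\[
w_i=(1+o(1))\Big(\frac{4\pi}m\Big)^m\frac{\area(T_i)}{\ell(\sigma_i)^m}.
\]
Since $g_\sigma-g_\sigma^0\to0$ uniformly, we conclude that
\[
J_i(R_i-A)=\frac{w_i}m\Big(\rho^m\sqrt{1-\rho^{-m}}-\rho^m+1\Big)+o(w_i)=w_i\Big(\frac1{2m}+O(e^{-mA})+o(1)\Big).
\]
Comparing the two expressions for the area of $\Sigma$ also gives $e^{-mR_i}\leq Cw_i$. Substitute these into (\ref{loss}), let $j\to\infty$, and then let $A\to\infty$. \qed

\medskip

For $n=4$ the constant can be checked independently. The Weyl operator of (\ref{bh}) has $|W|^2=3r^{-6}$, so each solid torus contributes $w_i/6$ to $\frac16\int|W|^2$, to leading order. This is the loss predicted by the Chern--Gauss--Bonnet formula.

The hypothesis that the cusps be modelled on real hyperbolic space cannot be dropped from Theorem \ref{main} or Corollary \ref{comp}. A product of two surfaces develops cusps at constant volume when a geodesic in one factor is pinched, and Fu, Hein and Jiang \cite{FHJ} describe a continuous family of K\"ahler--Einstein surfaces which develops a complex hyperbolic cusp. Our argument also says nothing about sequences which develop singularities at bounded distance from the basepoint, or which collapse everywhere. In particular, we have not settled the broader question of whether the volumes of \emph{all} closed $n$-manifolds with $\Ric=-(n-1)g$ form a well-ordered set.

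\end{document}
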